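\documentclass{elsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\Ab}{\mathcal{A}b}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\opp}{^{o}}
\newcommand{\Inj}[1]{\mathrm{Inj}\,{#1}}
\newcommand{\Mod}[1]{\mathrm{Mod}\,{#1}}
\newcommand{\Prod}[1]{\mathrm{Prod}({#1})}
\newcommand{\Htp}[1]{\mathbf{K}({#1})}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bD}{\mathbf{D}}

\begin{document}

\begin{frontmatter}

\title{The dual of Brown representability for homotopy categories of injectives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, in ZFC, a commutative local ring $R$ of cardinality
$\aleph_\omega$ such that the homotopy category of complexes of injective
$R$-modules has no set of cogenerators and its dual does not satisfy Brown
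representability. This category is well generated, so Neeman's problem on the
duals of well generated categories has a negative answer. The example also shows
that Modoi's criterion in terms of product generators does not extend to additive
categories without images or kernels. In the other direction, assuming a strongly
compact cardinal, we prove Brown representability for the dual of the homotopy
category of injectives over every ring of cardinality less than $\aleph_\omega$.
\end{abstract}

\begin{keyword}
Brown representability, Well generated triangulated category, Homotopy category
of injectives, Cogenerator \MSC 18G80, 16D50, 03E55
\end{keyword}

\end{frontmatter}

\section*{Introduction}

Let $\K$ be a triangulated category with products. One says that $\K\opp$
{\em satisfies Brown representability} when the functors $\K(X,-)$ are, up to
isomorphism, the only homological functors $\K\to\Ab$ which preserve products.
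Reversing the arrows gives Brown representability for $\K$ itself. Both
properties serve mainly to construct adjoints of triangulated functors.

Neeman proved in \cite{N} that every well generated category $\K$ satisfies Brown
representability, and left open whether the same is true of $\K\opp$. The answer
is positive for compactly generated categories \cite{ND,KB}. Modoi showed that it
is positive for homotopy categories of projective modules \cite{MP,MC} and for
left-complete derived categories of Grothendieck categories \cite{MD}. In
\cite{NR} a positive answer for all categories with a combinatorial model was
deduced from a statement of Rosick\'y, but the proof of that statement turned out
to contain a gap; see the introduction of \cite{MR}.

Our starting point is the main theorem of \cite{M}. Let $\A$ be an additive
category with products and split idempotents. An object of $\A$ is a {\em product
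generator} if all objects are direct factors of its powers. By \cite{MS}, such an
object exists whenever the dual of the homotopy category $\Htp\A$ satisfies Brown
representability. Modoi \cite[Theorem 10]{M} proved the converse when $\A$ has
images or kernels, and one would like to drop this hypothesis. The natural test
case is the category $\Inj R$ of injective modules over a ring $R$. It always has
a product generator, namely any injective cogenerator, but in general it has
neither images nor kernels. Since $\Htp{\Inj R}$ is well generated \cite{NI}, this
is also a test case for Neeman's problem. For coherent $R$ the category is
compactly generated \cite{St}, so its dual satisfies Brown representability.

We show that both questions have a negative answer. Theorem \ref{main} gives an
explicit commutative local ring $R$ of cardinality $\aleph_\omega$ for which
$\Htp{\Inj R}\opp$ does not satisfy Brown representability. It also provides the
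example asked for in \cite[Remark 11]{M}: a triangulated category with products
and coproducts which satisfies exactly one of the two forms of Brown
representability. No axioms beyond ZFC are used for this. We then extend the
positive part of Modoi's theorem: if there is a strongly compact cardinal, then
$\Htp{\Inj R}\opp$ satisfies Brown representability for all rings of cardinality
less than $\aleph_\omega$ (Theorem \ref{small}). So the size of the counterexample
cannot be lowered in ZFC, unless strongly compact cardinals are inconsistent.

The method is as follows. For each infinite cardinal $\lambda$ we build a sequence
of bounded complexes whose transition maps are invisible to complexes of
cardinality at most $\lambda$. Its homotopy colimit has no nonzero maps to such
complexes, and the difficulty is to keep this colimit from being zero. We achieve
this by making the $m$-th map a mapping cone inclusion built from $m+1$ modules,
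attached to the cardinals $\aleph_0,\dots,\aleph_m$. Several ingredients have
known sources. A product indexed by a proper class is used to contradict
representability in \cite{MS}; see also \cite{CN}. The choice of a branch in Lemma
\ref{gadget} is the simplest form of Shelah's black box (see \cite{EM}). The role
of $\aleph_0,\dots,\aleph_m$ is the same as in Kuratowski's free set theorem
\cite{Ku}. The ultraproduct argument of the last section is modelled on the one
for free modules in \cite{Sa}. A threshold at $\aleph_\omega$, for a different
question on complexes of injectives, appears in \cite{DH}.

Section \ref{obs} reduces the counterexample to the construction of one complex
for each cardinal. Section \ref{split} contains the modules from which these
complexes are built. In Section \ref{counter} we define the ring and prove the
main theorem. Section \ref{below} deals with rings of smaller cardinality.

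\section{An obstruction to representability}\label{obs}

Modules are right modules, and complexes are graded cohomologically. The shift
$X[1]$ has terms $X^{j+1}$ and differential $-d$. We write $|X|$ for the
cardinality of $\bigoplus_jX^j$, and $\bK_R(X,Y)$ for the morphisms in
$\Htp{\Mod R}$. Products in $\Htp{\Inj R}$ are computed termwise. We use three
standard facts about a complex $Y$ of injective $R$-modules.

\begin{itemize}
\item[(F1)] The functor $\bK_R(-,Y)$ vanishes on bounded acyclic complexes. Hence,
on bounded complexes, it factors through $\bD^b(R)$.
\item[(F2)] If $Y$ is bounded below, then $\bK_R(Z,Y)=\Hom_{\bD(R)}(Z,Y)$ for all
$Z$. In particular this group is zero if, in addition, $Y^j=0$ for $j>0$ and
$H^j(Z)=0$ for $j\leq0$.
\item[(F3)] If $Z\subseteq Z'$ and a chain map $Z\to Y$ extends to $Z'$ up to
homotopy, then it extends to $Z'$. (Extend the homotopy term by term.)
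\end{itemize}

We also use that, for every ring $R$, the category $\Htp{\Inj R}$ is well
generated and its inclusion into $\Htp{\Mod R}$ has a left adjoint $L$, which is a
triangulated functor (see \cite{NI}, and \cite{KA} for the adjoint). A set $\CS$
of objects of a triangulated category {\em cogenerates} if every nonzero object
has a nonzero map to a shift of an object of $\CS$.

\begin{lem}\label{class}
Let $R$ be a ring. Suppose that to every infinite cardinal $\lambda$ there is
assigned a complex $X(\lambda)$ of $R$-modules such that:
\begin{itemize}
\item[{\rm a)}] $\bK_R(X(\lambda),Y)=0$ for every complex of injectives $Y$ with
$|Y|\leq\lambda$;
\item[{\rm b)}] $\bK_R(X(\lambda),J)\neq0$ for some complex of injectives $J$.
\end{itemize}
Then $F(Y)=\prod_\lambda\bK_R(X(\lambda),Y)$ defines a homological product
preserving functor $\Htp{\Inj R}\to\Ab$ which is not representable. Moreover
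$\Htp{\Inj R}$ has no cogenerating set.
\end{lem}

\begin{pf}
By a), the factors of $F(Y)$ with $\lambda\geq|Y|$ are zero. So $F(Y)$ is a set,
once we identify an element with the family of its nonzero components. On any set
of objects, $F$ agrees with a product of a set of functors $\bK_R(X(\lambda),-)$.
Hence $F$ is homological and preserves products.

Suppose that $F$ is represented by $Z$, with universal element $\xi\in F(Z)$, and
take an infinite $\lambda\geq|Z|$. The $\lambda$-component of $\xi$ is zero. Every
element of every $F(J)$ is an image of $\xi$, so its $\lambda$-component is zero
too. This contradicts b).

Finally, $LX(\lambda)\neq0$ by b). Given a set of complexes of injectives, choose
$\lambda$ bounding their cardinalities. By a), $LX(\lambda)$ has no nonzero map to
a shift of any of them.
\end{pf}

\section{Epimorphisms which look split to small complexes}\label{split}

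Fix a field $k$; unadorned tensor products are over $k$. For an infinite regular
cardinal $\theta$ put
\[\Lambda(\theta)=k[x_b\mid b<\theta]/(x_bx_c\mid b,c<\theta)=k\oplus W,\]
where $W$ has basis $\{x_b\}$. We grade this algebra by giving $W$ {\em weight}
$1$. The field $k$ is a $\Lambda(\theta)$-module of weight $0$.

\begin{lem}\label{gadget}
For every infinite cardinal $\mu$ there is a graded $\Lambda(\theta)$-module
$U(\theta,\mu)=A\oplus B$, with $A$ of weight $0$ and $B$ of weight $1$, and a
graded homomorphism $\epsilon:U(\theta,\mu)\to k$, such that:
\begin{itemize}
\item[{\rm a)}] For every $k$-linear map $f:B\to N$ with $|N|\leq\mu$ there is
$u\in A$ with $\epsilon(u)=1$ and $f(x_bu)=0$ for all $b<\theta$.
\item[{\rm b)}] For every subspace $A'\subseteq A$ of dimension less than $\theta$
there is $b<\theta$ such that $x_b:A'\to B$ is injective.
\end{itemize}
\end{lem}

\begin{pf}
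Let $\Pi$ be the set of pairs $(\alpha,\beta)$ of distinct elements of $\mu^+$.
Let $A$ have a basis $u_\eta$, indexed by the functions $\eta:\theta\to\Pi$. Let
$B$ have a basis $e_{t,\alpha}$, where $\alpha<\mu^+$ and $t$ is a sequence in
$\Pi$ of length less than $\theta$. Put $x_bB=0$, $\epsilon(B)=0$,
$\epsilon(u_\eta)=1$, and
\[x_bu_\eta=e_{\eta|b,\alpha}-e_{\eta|b,\beta},\qquad
\hbox{where }(\alpha,\beta)=\eta(b).\]

a) We choose $\eta$ by recursion. Given $\eta|b$, the function
$\alpha\mapsto f(e_{\eta|b,\alpha})$ from $\mu^+$ to $N$ is not injective. Let
$\eta(b)$ be a pair of distinct elements with the same value. Then $u=u_\eta$
works.

b) The subspace $A'$ lies in the span of fewer than $\theta$ of the $u_\eta$. As
$\theta$ is regular, there is $b<\theta$ such that the restrictions $\eta|b$ of
these $\eta$ are pairwise distinct. The vectors $x_bu_\eta$ are then nonzero and
have disjoint supports, so they are linearly independent.
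\end{pf}

In the next two constructions we use an algebra $S=S'\otimes\Lambda$, where $S'$
is a commutative $k$-algebra and $\Lambda$ is a tensor product of algebras
$\Lambda(\theta)$. We regard $S'$-modules as $S$-modules on which the variables of
$\Lambda$ act as zero.

\begin{lem}\label{ghost}
Let $S=S'\otimes\Lambda(\theta)$, let $Z$ be a bounded complex of $S'$-modules,
and let $\lambda$ be an infinite cardinal. Put $U=U(\theta,\lambda^{|Z|})$. For
every complex $Y$ of $S$-modules with $|Y|\leq\lambda$, the map
$1\otimes\epsilon:Z\otimes U\to Z$ induces an injection
$\bK_S(Z,Y)\to\bK_S(Z\otimes U,Y)$.
\end{lem}

\begin{pf}
Let $\varphi:Z\to Y$ be a chain map with $\varphi(1\otimes\epsilon)=ds+sd$, where
$s$ is $S$-linear of degree $-1$. The space $N=\prod_j\Hom_k(Z^j,Y^{j-1})$ has
cardinality at most $\lambda^{|Z|}$. Apply Lemma \ref{gadget} a) to the map
$B\to N$, $e\mapsto s(-\otimes e)$, and let $u$ be the element obtained. The map
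$s'=s(-\otimes u)$ is $S'$-linear, and $x_bs'(z)=s(z\otimes x_bu)=0$ for all $b$.
So $s'$ is $S$-linear. Since $\epsilon(u)=1$, we have $\varphi=ds'+s'd$.
\end{pf}

For the rest of this section fix $m\geq0$, and put
\[\Lambda=\Lambda(\aleph_0)\otimes\dots\otimes\Lambda(\aleph_m),\qquad
V=U_0\otimes\dots\otimes U_m.\]
Here $\Lambda(\aleph_i)=k\oplus W_i$, and $U_i=A_i\oplus B_i$ is a module
$U(\aleph_i,\mu_i)$ for some $\mu_i$. Both $\Lambda$ and $V$ are graded by
$\Z^{m+1}$. The tensor product of the maps $\epsilon$ is denoted again by
$\epsilon:V\to k$.

For $n=(n_0,\dots,n_m)$ with $n_i\geq0$, write
$W^n=W_0^{\otimes n_0}\otimes\dots\otimes W_m^{\otimes n_m}$. Let $N$ be a graded
$\Lambda$-module whose weights lie in $\{0,1\}^{m+1}$. The spaces
$\Hom_k(W^e,N_e)$, for $e\in\{0,1\}^{m+1}$, form a commutative cube. Its edges in
direction $i$ are induced by the multiplication by $W_i$ on $N$. Let $\Phi(N)$ be
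the total complex of this cube, with the vertex $e$ in degree $\sum e_i$. If $N$
is concentrated in weight $0$, then $\Phi(N)=N$.

\begin{lem}\label{depth}
For every vector space $M$, the cohomology of $\Phi(M\otimes V)$ is concentrated
in degree $m+1$.
\end{lem}

\begin{pf}
Write $\Phi_m(M)=\Phi(M\otimes U_0\otimes\dots\otimes U_m)$, which is a functor of
$M$, and put $\Phi_{-1}(M)=M$. We use induction on $m$, the case $m=-1$ being
trivial. Separating the last direction of the cube, we see that $\Phi_m(M)$ is the
total complex of
\[\Phi_{m-1}(M\otimes A_m)\longrightarrow
\prod_{b<\aleph_m}\Phi_{m-1}(M\otimes B_m),\]
where the $b$-th component of the map is $\Phi_{m-1}(1\otimes x_b)$. By induction
both sides have cohomology only in their top degree $m$. It remains to show that
the map is injective on $H^m$.

A class $\xi\in H^m\Phi_{m-1}(M\otimes A_m)$ is represented by a linear map
defined on $W_0\otimes\dots\otimes W_{m-1}$. This space has dimension less than
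$\aleph_m$ (it is $k$ when $m=0$). Hence $\xi$ is the image of a class
$\xi'\in H^m\Phi_{m-1}(M\otimes A')$, for a subspace $A'\subseteq A_m$ of
dimension less than $\aleph_m$. By Lemma \ref{gadget} b), some $x_b:A'\to B_m$ is
injective. It is then a split monomorphism of vector spaces, so it induces an
injection on $H^m\Phi_{m-1}(M\otimes-)$. If $\xi$ is in the kernel of our map, it
follows that $\xi'=0$, and therefore $\xi=0$.
\end{pf}

By an {\em injective resolution} of a bounded complex we mean a termwise injective
quasi-isomorphism to a bounded below complex of injectives.

\begin{lem}\label{extend}
Let $S=S'\otimes\Lambda$, and let $Z$ be a complex of $S'$-modules concentrated in
degrees $-m,\dots,0$. Let $Z^+$ be the mapping cone of
$1\otimes\epsilon:Z\otimes V\to Z$, and let $Z^+\to E$ be an injective resolution
over $S$. Suppose that $I$ is a bounded complex of injective $S'$-modules with
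$I^j=0$ for $j>0$. Then every chain map $f:Z\to I$ extends along the inclusion
$Z\to\Hom_\Lambda(k,E)$.
\end{lem}

\begin{pf}
The $\Lambda(\aleph_i)$-module $k$ has a free resolution with terms
$\Lambda(\aleph_i)\otimes W_i^{\otimes n}$, whose differential multiplies the
first two factors. The tensor product $P$ of these resolutions is a free
resolution of $k$ over $\Lambda$, with summands $\Lambda\otimes W^n$.

Let $N$ be a graded $\Lambda$-module with weights in $\{0,1\}^{m+1}$. Each term of
$\Hom_\Lambda(P,N)$ is a finite direct sum of spaces $\Hom_k(W^n,N_e)$, and the
differential preserves $e-n$. The summands with $e=n$ form the complex $\Phi(N)$.
So $\Phi(N)$ is a natural direct summand of $\Hom_\Lambda(P,N)$. We extend $\Phi$
to bounded complexes by taking total complexes. This applies to $Z^+$, where $Z$
has weight $0$.

Since $S$ is free over $\Lambda$, the terms of $E$ are injective over $\Lambda$.
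We obtain maps of complexes of $S'$-modules
\[\Hom_\Lambda(k,E)\longrightarrow\Hom_\Lambda(P,E)\longleftarrow
\Hom_\Lambda(P,Z^+)\longrightarrow\Phi(Z^+),\]
of which the first two are quasi-isomorphisms. They define a morphism
$\Hom_\Lambda(k,E)\to\Phi(Z^+)$ in $\bD(S')$. Its restriction to $Z$ is the
inclusion $Z=\Phi(Z)\to\Phi(Z^+)$, which lies in a triangle
\[\Phi(Z\otimes V)\to Z\to\Phi(Z^+)\to\Phi(Z\otimes V)[1].\]
By Lemma \ref{depth}, applied to each term of $Z$, the cohomology of
$\Phi(Z\otimes V)$ lies in degrees at least $-m+(m+1)=1$. By (F2) there is no
nonzero morphism from this complex to $I$ in $\bD(S')$. Thus, in $\bD(S')$, the
map $f$ factors through $\Phi(Z^+)$, and hence through $\Hom_\Lambda(k,E)$. Now
apply (F2) and (F3).
\end{pf}

\section{A well generated category whose dual fails Brown representability}
\label{counter}

Take commuting variables $x_{m,i,b}$ and $y_m$, where $0\leq i\leq m<\omega$ and
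$b<\aleph_i$. Let $R$ be the $k$-algebra which they generate subject to the
relations
\begin{equation}\label{ring}
x_{m,i,b}\,x_{m,i,c}=0,\qquad y_m\,y_n=0,\qquad y_m\,x_{m,i,b}=0,
\end{equation}
for all values of the indices. All the generators are nilpotent, so $R$ is local.
Its dimension over $k$ is $\aleph_\omega$.

Let $S$ be the subalgebra generated by the $x_{m,i,b}$. It is the tensor product
of one copy of $\Lambda(\aleph_i)$ for each pair $(m,i)$. Let $\fa_m$ be the ideal
of $S$ generated by the variables $x_{m,i,b}$ with first index $m$. Then
\[R=S\oplus\bigoplus_{m\geq0}Sy_m,\qquad Sy_m\cong S/\fa_m.\]
We regard $S$-modules as $R$-modules on which all the $y_m$ act as zero. For an
$S$-module $N$, let $\rho_mN$ be the submodule of elements annihilated by $\fa_m$.
If $N$ is injective, then $\rho_mN$ is an injective $S/\fa_m$-module.

\begin{lem}\label{tower}
Let $\lambda$ be an infinite cardinal. There are complexes of $S$-modules $X_m$
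and $I_m$, concentrated in degrees $-m,\dots,0$, and chain maps
\[g_m:X_m\to X_{m+1},\qquad f_m:X_m\to I_m,\qquad a_m:\rho_mI_{m+1}\to I_m
\qquad(m\geq0)\]
with the following properties:
\begin{itemize}
\item[{\rm a)}] $X_0=k$, and $\fa_nX_m=0$ for $n\geq m$.
\item[{\rm b)}] $g_m$ induces the zero map $\bK_S(X_{m+1},Y)\to\bK_S(X_m,Y)$ for
every complex $Y$ of $S$-modules with $|Y|\leq\lambda$.
\item[{\rm c)}] The terms of $I_m$ are injective, $f_0\neq0$, and
$a_mf_{m+1}g_m=f_m$.
\end{itemize}
\end{lem}

Note that the composite in c) makes sense, because $\fa_mX_m=0$.

\begin{pf}
Put $X_0=k$. Given $X_m$, put $Z_0=X_m$ and
\[Z_{i+1}=Z_i\otimes U(\aleph_i,\lambda^{|Z_i|})\qquad(0\leq i\leq m),\]
where the variables $x_{m,i,b}$ act on the new factor. Let $X_{m+1}$ be the
mapping cone of the composite $Z_{m+1}\to\dots\to Z_0=X_m$ of the maps
$1\otimes\epsilon$, and let $g_m$ be the inclusion. Then a) holds, and $X_{m+1}$
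lies in degrees $-m-1,\dots,0$. If $|Y|\leq\lambda$, then $m+1$ applications of
Lemma \ref{ghost} show that $\bK_S(X_m,Y)\to\bK_S(Z_{m+1},Y)$ is injective. The
exact sequence of the cone gives b).

For each $m$ choose an injective resolution $X_m\to E_m$ over $S$, with $E_m^j=0$
for $j<-m$. Let $I_m$ be the quotient of $E_m$ by its terms of positive degree,
and let $f_m:X_m\to I_m$ be the induced map. Clearly $f_0\neq0$. The map $f_m$
takes values in $\rho_mI_m$, which is a bounded complex of injective
$S/\fa_m$-modules with no terms in positive degrees.

Apply Lemma \ref{extend}, with $\Lambda$ the subalgebra generated by the variables
with first index $m$, with $S'\cong S/\fa_m$ generated by the other variables, and
with $Z=X_m$. It extends $f_m$ to a chain map
$\rho_mE_{m+1}\to\rho_mI_m\subseteq I_m$. This map vanishes in positive degrees,
so it factors through $\rho_mI_{m+1}$. The resulting map is the required $a_m$.
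\end{pf}

We now assemble the $X_m$ into a single complex of $R$-modules. Put $X_{-1}=0$ and
$C_m=X_m\oplus X_{m-1}$. For $m\geq1$ let $y_{m-1}$ act on $C_m$ by
\[y_{m-1}(x,x')=(g_{m-1}x',0),\]
and let all the other $y_n$ act as zero. Since $\fa_{m-1}X_{m-1}=0$, the relations
(\ref{ring}) hold. We get short exact sequences of complexes of $R$-modules
\begin{equation}\label{ses}
0\to X_{m+1}\to C_{m+1}\to X_m\to0.
\end{equation}
Let $\partial:C_{m+1}\to C_m$ be the composite $C_{m+1}\to X_m\to C_m$, that is,
$\partial(x'',x)=(x,0)$. Then $\partial^2=0$. Define
\[X(\lambda)=\bigoplus_{m\geq0}C_m[m],\qquad
\hbox{with differential }(-1)^md+\partial\hbox{ on the $m$-th summand.}\]
The construction of $X(\lambda)$ from $\lambda$ involves no choices.

\begin{lem}\label{vanish}
If $Y$ is a complex of injective $R$-modules with $|Y|\leq\lambda$, then
$\bK_R(X(\lambda),Y)=0$.
\end{lem}

\begin{pf}
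Let $T_n=\bigoplus_{m\leq n}C_m[m]$, a bounded subcomplex of $X(\lambda)$. The
sequence $0\to X_n\to C_n\to\dots\to C_0\to0$ is exact, so the inclusion
$X_n[n]\to T_n$ is a quasi-isomorphism. The subcomplex
$C_{n+1}[n+1]\oplus X_n[n]$ of $T_{n+1}$ is a shifted cone of $C_{n+1}\to X_n$.
Therefore, in $\bD^b(R)$, the inclusion $T_n\to T_{n+1}$ corresponds, up to sign
and shift, to the connecting morphism $X_n\to X_{n+1}[1]$ of (\ref{ses}).

The sequence (\ref{ses}) is the pushout along $g_n$ of the exact sequence
\[0\to X_n\to X_n\oplus X_n\to X_n\to0,\]
in whose middle term $y_n(x,x')=(x',0)$ and the other $y$'s act as zero. So the
connecting morphism factors through $g_n[1]$.

Let $Y'\subseteq Y$ be the subcomplex annihilated by all the $y_m$. For every
complex $Z$ of $S$-modules we have $\bK_R(Z,Y[j])=\bK_S(Z,Y'[j])$. By Lemma
\ref{tower} b), the map $g_n$ induces zero on $\bK_R(-,Y[j])$ for all $j$. By
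(F1), all the maps
\[\bK_R(T_{n+1},Y[j])\to\bK_R(T_n,Y[j])\]
are zero. The inclusions $T_n\to T_{n+1}$ are termwise split and their union is
$X(\lambda)$, so there is an exact sequence
\[0\to{\varprojlim}^1\,\bK_R(T_n,Y[-1])\to\bK_R(X(\lambda),Y)\to
\varprojlim\bK_R(T_n,Y)\to0.\]
Both outer terms vanish.
\end{pf}

\begin{lem}\label{survive}
There is a complex $J$ of injective $R$-modules with $\bK_R(X(\lambda),J)\neq0$.
\end{lem}

\begin{pf}
Put $J_m=\Hom_S(R,I_m)$, with $(r\varphi)(r')=\varphi(rr')$. This is a complex of
injective $R$-modules in degrees $-m,\dots,0$. Let $\iota:I_m\to J_m$ be the
$R$-linear map given by $\iota(z)(r)=rz$. For $\varphi\in J_{m+1}$ the element
$\varphi(y_m)$ is annihilated by $\fa_m$, so we may define a chain map
\[\delta:J_{m+1}\to J_m,\qquad\delta(\varphi)=\iota\,a_m(\varphi(y_m)).\]
It is $S$-linear. It is also $R$-linear, since $y_ny_m=0$ gives
$\delta(y_n\varphi)=0=y_n\delta(\varphi)$. Moreover $\delta^2=0$, because
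$\iota(z)(y_n)=0$ for all $n$. Define
\[J=\bigoplus_{m\geq0}J_m[m],\qquad
\hbox{with differential }(-1)^md+\delta\hbox{ on the $m$-th summand.}\]
The summand $J_m[m]$ lies in degrees $-2m,\dots,-m$. So each term of $J$ is a
finite direct sum of injective modules, and $J^0=J_0^0$, $J^{-1}=J_1^0$.

Let $\pi:C_m\to X_m$ be the first projection, which is an $S$-linear chain map.
Define $R$-linear chain maps
\[\psi_m:C_m\to J_m,\qquad\psi_m(c)(r)=f_m\pi(rc).\]
We have $\psi_m(x,0)=\iota f_m(x)$. By Lemma \ref{tower} c),
\[\delta\psi_{m+1}(x'',x)=\iota\,a_mf_{m+1}g_m(x)=\iota f_m(x)
=\psi_m\partial(x'',x).\]
Thus the $\psi_m$ form a chain map $\psi:X(\lambda)\to J$.

Suppose that $\psi=dh+hd$ for an $R$-linear map $h$. The element $1\in k=C_0$ is a
cycle of degree $0$, annihilated by $y_0$. Hence $\varphi=h(1)\in J_1^0$ satisfies
$\varphi(y_0)=(y_0\varphi)(1)=0$. It follows that
$\psi(1)=d\varphi=\delta(\varphi)=0$. But $\psi(1)=\iota f_0(1)\neq0$. So $\psi$
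is not null-homotopic.
\end{pf}

Lemmas \ref{vanish} and \ref{survive} verify the hypotheses of Lemma \ref{class},
and we have proved:

\begin{thm}\label{main}
Let $k$ be a field, and let $R$ be the commutative local $k$-algebra defined by
{\rm(\ref{ring})}. Then $\Htp{\Inj R}$ has no cogenerating set, and
$\Htp{\Inj R}\opp$ does not satisfy Brown representability. If
$|k|\leq\aleph_\omega$, then $|R|=\aleph_\omega$.
\end{thm}

\begin{cor}\label{conseq}
The following statements hold.
\begin{itemize}
\item[{\rm a)}] There is an additive category $\A$ with products, split
idempotents and a product generator, such that $\Htp\A\opp$ does not satisfy Brown
representability.
\item[{\rm b)}] There is a well generated triangulated category whose dual does
not satisfy Brown representability.
\item[{\rm c)}] There is a triangulated category $\K$ with products and coproducts
such that $\K\opp$ satisfies Brown representability and $\K$ does not.
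\item[{\rm d)}] There is a triangulated product preserving functor from a well
generated category to $\bD(k)$ which has no left adjoint.
\end{itemize}
\end{cor}

\begin{pf}
For a) take $\A=\Inj R$, and for b) take $\Htp{\Inj R}$. A well generated category
has products and coproducts and satisfies Brown representability
\cite[Chapter 8]{N}. So $\K=\Htp{\Inj R}\opp$ proves c).

For d), the functor $F$ of Lemma \ref{class} takes values in $k$-vector spaces.
Identify $\bD(k)$ with the category of graded vector spaces, whose triangles are
the long exact sequences. Then $Y\mapsto(F(Y[j]))_{j\in\Z}$ is a triangulated
product preserving functor $\Htp{\Inj R}\to\bD(k)$. If it had a left adjoint, the
value of this adjoint at $k$ would represent $F$.
\end{pf}

\begin{rem}
{\rm The category $\Htp{\Inj R}$ is the homotopy category of a combinatorial
stable model category (see \cite{PS}). So Neeman's problem has a negative answer
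also for the class of categories considered in \cite{NR}. Passing to opposite
categories in Corollary \ref{conseq} a) shows that the hypothesis on images or
cokernels cannot be dropped from the dual criterion \cite[Remark 12]{M} either.}
\end{rem}

\section{Rings of cardinality less than $\aleph_\omega$}\label{below}

In this section $R$ is any ring with $|R|\leq\aleph_n$, where $n<\omega$, and
$\kappa$ is a strongly compact cardinal. This means that $\kappa$ is uncountable
and regular, and that every $\kappa$-complete filter extends to a
$\kappa$-complete ultrafilter. Such a cardinal is strongly inaccessible. Put
$\tau=\aleph_{n+1}$.

Let $\CS$ be a set of representatives of the complexes of injective $R$-modules
$Y$ with $|Y|<\kappa$, closed under shifts. Let $\Prod\CS$ consist of the direct
factors, in $\Htp{\Inj R}$, of products of objects of $\CS$. An object is
{\em $\CS$-cofiltered} if it is the homotopy limit of a tower
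$H_0\leftarrow H_1\leftarrow\cdots$ in which $H_0$ and the fibres of all the maps
lie in $\Prod\CS$. We use two known results.

\begin{itemize}
\item[(R1)] If every object of a triangulated category with products is cofiltered
by a fixed set closed under shifts, then the dual category satisfies Brown
representability \cite[Theorem 8]{M}.
\item[(R2)] Over a ring of cardinality at most $\aleph_n$, every module has a pure
injective resolution of length at most $n+1$ (\cite{GJ}; see also
\cite[Chapter 7]{JL}).
\end{itemize}

Call an inclusion of complexes $Z\subseteq Y$ {\em cellular} if there is a
continuous chain of subcomplexes $(Z_\beta)_{\beta\leq\tau}$, with $Z_0=Z$ and
$Z_\tau=Y$, whose quotients $Z_{\beta+1}/Z_\beta$ are contractible. The next lemma
is a case of the argument of Eklof and Trlifaj \cite{ET}.

\begin{lem}\label{cell}
{\rm a)} If $Z\subseteq Y$ is cellular, then every chain map from $Z$ to a complex
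of injectives $H$ extends to $Y$.

{\rm b)} Every complex $Z$ with $|Z|<\kappa$ has a cellular inclusion into a
complex of injectives $Y$ with $|Y|<\kappa$.
\end{lem}

\begin{pf}
a) We extend along the chain, taking unions at limit ordinals. A chain map
$Z_\beta\to H$ extends termwise to a graded map $f$ on $Z_{\beta+1}$. Then $df-fd$
is a cycle in the complex $\Hom_R(Z_{\beta+1}/Z_\beta,H)$, which is acyclic. So
$df-fd=ds-sd$ for a graded map $s$ vanishing on $Z_\beta$, and $f-s$ is the
required extension.

b) Write $D^j(M)$ for the contractible complex with $M$ in degrees $j$ and $j+1$.
Given $Z_\beta$, let $E^j$ be the injective hull of $Z_\beta^j$. Define
$Z_{\beta+1}$ as the pushout of
\[Z_\beta\longleftarrow\bigoplus_jD^j(Z_\beta^j)\longrightarrow
\bigoplus_jD^j(E^j).\]
Then $Z_{\beta+1}/Z_\beta\cong\bigoplus_jD^j(E^j/Z_\beta^j)$ is contractible, and
the inclusion $Z_\beta^j\to Z_{\beta+1}^j$ factors through $E^j$. Take unions at
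limit ordinals and put $Y=Z_\tau$. Since $\tau$ is regular and $\tau>|R|$, a map
from a right ideal to $Y^j$ has its image in some $Z_\beta^j$, and therefore
extends to $R$. So $Y^j$ is injective by Baer's criterion. Finally $|Y|<\kappa$,
because $\kappa$ is strongly inaccessible.
\end{pf}

\begin{lem}\label{power}
Let $Q$ be a complex of $R$-modules with $|Q|<\kappa$, and let $\Omega$ be any
set. Then $L(Q^\Omega)\in\Prod\CS$, where $Q^\Omega$ is the termwise power.
\end{lem}

\begin{pf}
Let $T$ range over the subsets of $\Omega$ of cardinality less than $\kappa$.
Choose a $\kappa$-complete ultrafilter $\CU$ on the set of these subsets which
contains $\{T\mid i\in T\}$ for every $i\in\Omega$. By Lemma \ref{cell} b) there
are cellular inclusions $Q^T\subseteq Y_T$ with $Y_T\in\CS$. The restriction maps
$Q^\Omega\to Q^T$ give a chain map $\alpha:Q^\Omega\to\prod_TY_T$.

Form the termwise ultraproducts $Q^*=\prod_TQ^T/\CU$ and $Y^*=\prod_TY_T/\CU$. The
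ultraproducts of the given chains form a chain from $Q^*$ to $Y^*$. Its successive
quotients are ultraproducts of contractible complexes, hence contractible. The
chain is continuous, because $\CU$ is $\kappa$-complete and $\tau<\kappa$. Thus
$Q^*\subseteq Y^*$ is cellular.

The canonical map $Q^\Omega\to Q^*$ has a retraction $r$, defined as follows.
Given an element of $Q^*$ represented by $(q_T)$, and given $i\in\Omega$, the value
$q_T(i)$ is defined for $\CU$-almost all $T$. Since $|Q|<\kappa$, it is the same
for $\CU$-almost all $T$. We take this value as the $i$-th coordinate of the image
under $r$. Clearly $r$ is an $R$-linear chain map.

Let $\eta:Q^\Omega\to L(Q^\Omega)$ be a chain map representing the unit of the
adjunction. By Lemma \ref{cell} a), the map $\eta r$ extends to $Y^*$. Composing
this extension with $\prod_TY_T\to Y^*$, we get a map $\gamma$ with
$\gamma\alpha=\eta$. On the other hand $\alpha=\alpha'\eta$ in $\Htp{\Mod R}$ for
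some $\alpha'$, because $\prod_TY_T$ is a complex of injectives. So
$\gamma\alpha'\eta=\eta$, and the universal property of $\eta$ gives
$\gamma\alpha'=1$. Hence $L(Q^\Omega)$ is a direct factor of $\prod_TY_T$.
\end{pf}

\begin{thm}\label{small}
Assume that there is a strongly compact cardinal. Then $\Htp{\Inj R}\opp$
satisfies Brown representability for every ring $R$ with $|R|<\aleph_\omega$.
\end{thm}

\begin{pf}
We keep the notation above. Let $\Gamma$ be the ring which is free over $R$ on
elements $1$, $e_j$, $d_j$ ($j\in\Z$) commuting with $R$, where the only nonzero
products among the $e_j$ and $d_j$ are $e_j^2=e_j$ and $e_jd_j=d_je_{j+1}=d_j$.
Then $|\Gamma|\leq\aleph_n$. A complex $H$ of $R$-modules gives a $\Gamma$-module
$\bigoplus_jH^j$. Conversely $M\mapsto(Me_j)_j$ is an exact product preserving
functor from $\Gamma$-modules to complexes, and it recovers $H$ from this module.

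Let $G$ be the product of the character modules $N^\vee=\Hom_\Z(N,\mathbb{Q}/\Z)$,
where $N$ runs over the finitely presented left $\Gamma$-modules up to
isomorphism. Then $|G|<\kappa$. Every pure injective $\Gamma$-module $M$ is a
direct factor of a power of $G$. Indeed, $M$ is a direct factor of $M^{\vee\vee}$,
and $M^\vee$ is a pure quotient of a direct sum of finitely presented modules. Let
$Q$ be the complex associated with $G$.

Now let $H$ be a complex of injectives. By (R2), applied to $\Gamma$, there is an
exact sequence of complexes
\[0\to H\to P_0\to P_1\to\dots\to P_{n+1}\to0\]
in which every $P_i$ is a direct factor of a power of $Q$. By Lemma \ref{power} we
have $LP_i\in\Prod\CS$. Let $H_i$ be the total complex of $P_0\to\dots\to P_i$.
Then $H_0=P_0$, and there are triangles
\[P_{i+1}[-i-1]\to H_{i+1}\to H_i\to P_{i+1}[-i]\]
in $\Htp{\Mod R}$. If $Y$ is a complex of injectives, then $\Hom_R(-,Y)$ takes
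exact sequences of complexes to exact sequences of complexes. Hence $H\to H_{n+1}$
induces an isomorphism on $\bK_R(-,Y)$, and so $H\cong LH_{n+1}$.

The tower $LH_0\leftarrow\dots\leftarrow LH_{n+1}$, continued by identity maps,
shows that $H$ is $\CS$-cofiltered. The theorem follows from (R1).
\end{pf}

Choosing a field $k$ of the appropriate cardinality in Theorem \ref{main}, we
obtain the exact threshold:

\begin{cor}
Assume that there is a strongly compact cardinal, and let $\nu$ be an infinite
cardinal. Then $\Htp{\Inj R}\opp$ satisfies Brown representability for all rings
$R$ of cardinality $\nu$ if and only if $\nu<\aleph_\omega$.
\end{cor}

\begin{rem}
{\rm The strongly compact cardinal is essential to our proof of Lemma \ref{power},
and we do not know whether Theorem \ref{small} can be proved in ZFC. Nor do we
know whether the dual of an $\aleph_1$-compactly generated category can fail Brown
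representability.}
\end{rem}

\end{document}
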